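# A Fekete–Szegő theorem in every dimension

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $R$ be a finitely generated integral domain containing $\mathbb Z$, and let $\mathcal U=\operatorname{Spec}R$. The basic case is $\mathcal U=\mathbb A^n_{\mathbb Z}$. An *integral point* is an element $x\in\mathcal U(\overline{\mathbb Z})$. Its conjugates form a finite set $O(x)\subset\mathcal U(\mathbb C)$, with uniform probability measure $\delta_x$. *Symmetric* means invariant under complex conjugation. A sequence is *generic* if it eventually leaves every proper closed subset.

Which compact sets have Zariski dense sets of integral points with all conjugates nearby, and how can those conjugates be distributed?

**Previous results.** In dimension one, the first question was answered by Fekete and Szegő [FS] for $\mathbb A^1$ and by Rumely [R1, R2] for curves. The second was answered by Smith [Sm] and Orloski–Sardari [OS] for $\mathbb A^1$, and recently by Qu–Yang [QY] for curves.

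In higher dimension, Chinburg's sectional capacity [Chi] gives a sufficient condition for non-density. Chinburg, Moret-Bailly, Pappas and Taylor [CMPT] proved density when the open set contains the preimage of a large polydisc under a finite morphism, and raised the problem of a complete Fekete–Szegő theorem. Szachniewicz [Sz] constructs algebraic points with prescribed limiting behaviour in all dimensions, but those points need not be integral or have confined conjugates.

We answer both questions in every dimension. To my knowledge, the following results are new already for $\mathbb A^2$.

**Theorem A.** *Let $K\subset\mathcal U(\mathbb C)$ be compact and symmetric. Exactly one of the following holds.*

1. *Some nonzero $f\in R$ satisfies $|f|<1$ on $K$.*
2. *For every open $\Omega\supset K$, the integral points $x$ with $O(x)\subset\Omega$ are Zariski dense.*

**Theorem B.** *For a symmetric, compactly supported probability measure $\mu$ on $\mathcal U(\mathbb C)$, the following are equivalent.*

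1. *$\int\log|f|\,d\mu\ge0$ for every nonzero $f\in R$.*
2. *There is a generic sequence of integral points $x_i$ such that $\delta_{x_i}\to\mu$ and $O(x_i)$ eventually lies in every neighbourhood of $\operatorname{supp}\mu$.*

Let $g:\mathbb C^n\to\mathbb R$ be continuous and symmetric, with $g(z)=\log|z|+o(\log|z|)$, where $|z|=\max|z_i|$. Let $h_g$ be the Weil height on $\overline{\mathbb Q}^n$ with its archimedean term replaced by $\int g\,d\delta_x$. The case $n=1$ of the next result is due to Burgos Gil, Menares, Qu and Sombra [BMQS].

**Corollary C.** *The essential minimum of $h_g$ equals*
$$\sup_{a\ge0,\ 0\ne f\in\mathbb Z[z]}\ \inf_{\mathbb C^n}\,(g-a\log|f|),$$
*and it is the limit of the heights of a generic sequence of integral points.*

**Method.** Ikoma [I2] showed, by slicing small sections according to their order of vanishing, that the derivative of the arithmetic volume along a base condition is a restricted volume. We use this idea twice. In §5 it shows that certain nef divisors $A$ of almost maximal volume have very little mass on the boundary. In §6 we optimize over base conditions to obtain a small nef divisor that exceeds $A$ on every boundary component. This forces the boundary of a suitable curve to be negative definite, so that Rumely's theorem applies.

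The optimization is modelled on the variational solution of Minkowski's problem. Its use as a barrier was suggested by the auxiliary Monge–Ampère equations of Guo–Phong–Sturm.

## 2. Conventions and quoted results

On an integral projective flat $\mathbb Z$-scheme, an *arithmetic divisor* $T$ is a $\mathbb Q$-Cartier divisor with a continuous symmetric Green function $g_T$. A section $\phi\in H^0(T)$ has pointwise norm $\|\phi\|=|\phi|e^{-g_T}$, and is *small* if $\|\phi\|\le1$ everywhere. We write $T\ge0$ if the divisor is effective and $g_T\ge0$. Put $\mathbf 1=(0,1)$.

*Nef* means relatively nef, with plurisubharmonic (psh) Green function and nonnegative heights. We call $A$ *ample* if its divisor is ample and $A-c\mathbf 1$ is nef for some $c>0$. Divisors are identified with their birational pullbacks. Over $\mathbb F_p$ we use ordinary divisors and multiply intersection numbers by $\log p$. For nef $N$ on a normal model of dimension $n+1$,
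$$N^n\cdot T=\sum_\Gamma \operatorname{ord}_\Gamma(T)\,N^n\cdot\Gamma+\int g_T\,c_1(N)^n. \tag{1}$$

For a finite set $S$ of rational functions, not all zero, put $M_S=\max_{0\ne\phi\in S}(-\widehat{\operatorname{div}}\,\phi)$. This is a nef divisor on a blow-up, with Green function $\log\max|\phi|$. If $S$ consists of small sections of $T$, then $M_S\le T$.

We use the following results, where $d$ is the dimension of the scheme. See [M] for continuous Green functions.

**(F1)** [Y1] For nef $N,N'$, one has $\operatorname{vol}(N)=N^d$ and $\operatorname{vol}(N-N')\ge N^d-dN^{d-1}N'$.

**(F2)** [Y2, Che, I1] On big divisors, $\operatorname{vol}^{1/d}$ is concave and $\operatorname{vol}$ has a linear directional derivative. For nef $N,N'$, one has $(N'N^{d-1})^d\ge N'^d(N^d)^{d-1}$.

**(F3)** [Z] If $A$ is ample and the generic fibre is smooth, there is $c>0$ such that, for large divisible $m$, the lattice $H^0(mA)$ has a basis of norm at most $e^{-cm}$.

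**(F4)** [B] On an ample line bundle over an $n$-dimensional complex projective manifold, the psh envelope of a smooth metric is $C^{1,1}$. Its Monge–Ampère measure is that of the smooth metric, restricted to the contact set. For large $m$, an $L^2$-orthonormal basis of the $m$-th power satisfies $C^{-1}\le\sum\|s_i\|^2\le Cm^n$ in the envelope metric.

**(F5)** [R1, R2] Let $\mathcal S$ be a regular projective arithmetic surface and $\Delta$ a reduced divisor with a horizontal component. Let $E\subset\mathcal S(\mathbb C)\setminus\Delta(\mathbb C)$ be a symmetric finite union of disjoint closed analytic discs that meets every connected component. For each component $\Gamma$ of $\Delta$, put $\hat\Gamma=(\Gamma,g_\Gamma)$, where $g_\Gamma$ vanishes on $E$ and is harmonic off $E\cup\Gamma(\mathbb C)$. *If $(\hat\Gamma\cdot\hat\Gamma')$ is negative definite, then infinitely many algebraic points have closure disjoint from $\Delta$ and all conjugates in $E$.*

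Statement (F5) is Rumely's theorem, as recalled in [QY, §1.2], for the adelic set given by $E$ and the points reducing outside $\Delta$. Indeed, eliminating the vertical components turns our matrix into the Galois-invariant part of Rumely's Green matrix, up to normalization [BCL, §5.B]. Negative definiteness then says that the capacity exceeds $1$.

We also use the standard compactness and uniform exponential integrability of normalized quasi-psh functions.

## 3. Two counting lemmas

The first lemma is the slicing inequality underlying [I2].

**Lemma 1.** *Let $\Lambda_0\supset\dots\supset\Lambda_r$ be abelian groups, let $S\subset\Lambda_0$ be finite, and put $S'=S-S$. Then*
$$\#S\le\#(S'\cap\Lambda_r)\prod_{i<r}\#\operatorname{im}\big(S'\cap\Lambda_i\to\Lambda_i/\Lambda_{i+1}\big).$$

*Proof.* Partition $S$ successively modulo $\Lambda_1,\dots,\Lambda_r$, and subtract a fixed element in each class. ∎

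We call these images *slices*. In a normed lattice of rank $\rho$, doubling a ball multiplies its number of lattice points by $e^{O(\rho)}$. Also, if $\rho(t)$ is the rank of the span of the vectors of norm at most $e^{-t}$, then Minkowski's second theorem gives
$$\log\#(\text{unit ball})=\int_0^\infty\rho(t)\,dt+O(\rho\log(\rho+1)). \tag{2}$$

The second lemma is a uniform Fujita approximation, proved by the method of [BC].

**Lemma 2.** *Let $Y$ be an integral projective $\mathbb Z$-scheme, flat or vertical, of dimension $d\ge2$, and let $A$ be ample on $Y$. Uniformly over finite sets $S$ of rational functions with $M_S\cdot A^{d-1}\le m$,*
$$\log\#S\le M_S^d/d!+o(m^d).$$

*Proof.* We may assume that $Y$ is normal and $1\in S$. Let $k_0$ be the field of constants and $e$ the transcendence degree of the function field. The geometric degree of $M_S$ is $O(m)$. Hence a fixed flag valuation over $\overline{k_0}$ maps the nonzero elements of the span of $S$ into a box of side $O(m)$ in $\mathbb Z^e$.

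Let $W\ne0$ be a subspace of $k_0S$, and let $P$ be the set of values on $\overline{k_0}W$. Then $\dim W=\#P$, and $\dim W^l$ is at least the size of the $l$-fold sumset of $P$. If $P-P$ generates a lattice of index $\iota$, that size is asymptotic to $l^e\operatorname{vol}(\operatorname{conv}P)/\iota$, by Khovanskii's theorem. Counting lattice points gives $\#P\le\operatorname{vol}(\operatorname{conv}P)/\iota+O(m^{e-1})$. If the lattice has smaller rank, then $\#P=O(m^{e-1})$. Thus
$$\dim W\le\liminf_{l\to\infty} l^{-e}\dim W^l+O(m^{e-1}). \tag{3}$$
For vertical $Y$, taking $W=k_0S$ proves the lemma.

For flat $Y$, give $\mathbb ZS$ the norm with unit ball $\operatorname{conv}(\pm S)$. It dominates the supremum norm of $M_S$. Let $W_t$ be the $k_0$-span of the vectors of norm at most $e^{-t}$. If $W_t\neq0$, then $t\,\mathbf 1\cdot A^{d-1}\le m$, so $t=O(m)$.

The space $W_t^l$ is spanned over $\mathbb Q$ by sections of $lM_S$ of norm $O(e^{-lt})$. By (2), Fatou's lemma and (3),
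$$\frac{M_S^d}{d!}\ge\int_0^\infty\liminf_l\frac{\dim_{\mathbb Q}W_t^l}{l^{d-1}}\,dt\ge\int_0^\infty\dim_{\mathbb Q}W_t\,dt-O(m^{d-1}).$$
By (2) again, the last integral is at least $\log\#S-o(m^d)$. ∎

## 4. A divisor of maximal volume

The two alternatives of Theorem A exclude each other: if $|f|<1$ on $O(x)$, then the algebraic integer $f(x)$ is zero. Through §8, **assume that alternative 1 fails**, and fix $\Omega\supset K$.

### Reductions

Replace $R$ by $R[t_1,t_2]$ and $K$ by its product with the closed unit bidisc. Cauchy's inequality preserves our assumption. The generic fibre now has dimension $n\ge2$.

Next replace $R$ by its integral closure in $\operatorname{Frac}(R)(\sqrt{-1})$, and pull back $K$. This also preserves the assumption. Given $|f|<1$ upstairs, take its norm to the normalization of $R$, raise it to a high power, and multiply by a nonzero element of the conductor. In both reductions, dense sets of integral points push forward to dense sets.

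Embed $\mathcal U$ in affine space and take its projective closure. Normalizing and resolving the generic fibre gives a normal projective $\mathcal X$ with $X=\mathcal X(\mathbb C)$ smooth. Let $D$ be the pullback of the hyperplane at infinity, with Fubini–Study Green function plus $1$. It is effective, nef and big. The scheme $\mathcal X^\circ=\mathcal X\setminus|D|$ is proper and birational over $\mathcal U$, so $\mathcal O(\mathcal X^\circ)=R$.

Pull back $K$ and $\Omega$. After shrinking $\Omega$, choose symmetric open sets with
$$K\subset\Omega_1\Subset\Omega_2\Subset\Omega_3\Subset\Omega\Subset\mathcal X^\circ(\mathbb C).$$
Conjugation fixes no component of $X$. Moreover $K$ meets every component. Otherwise Minkowski's theorem would give a nonzero integer of the field of constants with absolute value less than $1$ on $K$.

Fix an ample $H$ with smooth positive curvature, such that $H-\mathbf 1$ is nef and $H$ is generated by sections of norm at most $e^{-1}$. Since $D$ is big, after taking multiples and changing $H$ by linear equivalence we may assume $H\le D$.

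**Lemma 3.** *If $f\in R$ and $|f|\le e^m$ on $\Omega_1$, where $m\ge1$, then the poles of $f$ on $\mathcal X$ have order $O(m)$.*

*Proof.* Cover $K$ by finitely many polydiscs whose triples lie in $\Omega_1$. Up to an error of $1/3$ on $K$, such an $f$ is determined by $O(m^n)$ Taylor coefficients, each specified to $O(m)$ digits. Distinct elements of $R$ differ by at least $1$ somewhere on $K$. So there are at most $e^{O(m^{n+1})}$ such $f$.

Put $N=M_{\{1,f\}}$. Small sections of $k(N+mD)$ lie in $R$ and are bounded by $e^{O(km)}$ on $\Omega_1$. Hence $(N+mD)^{n+1}=O(m^{n+1})$, and $NH^n\le ND^n=O(m)$. Now apply (1) to $H^n\cdot N$. ∎

Let $L$ have divisor $H+\tau D$ and smooth Green function $g_L=g_H+\chi$. Here $\chi\ge0$, $\chi=0$ on $\Omega_1$, and $\chi=\tau g_D+C_1$ outside $\Omega_2$. Then $L\ge H$. Choose the integer $\tau$ large, and then $C_1$ large. Compactness of quasi-psh functions and Lemma 3 give:

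**(L1)** If a possibly singular psh Green function for the divisor of $L$ is at most $g_L+1$ on $\Omega_1$, then it is at most $g_L-1$ outside $\Omega_2$.

**(L2)** If $\phi\in H^0(\mathcal X^\circ,mH)$ and $\|\phi\|_{mL}\le e^m$ on $\Omega_1$, then $\phi\in H^0(\mathcal X,mL)$ and $\|\phi\|_{mL}\le1$ outside $\Omega_2$.

Put $V=\operatorname{vol}(L)>0$, and let $(n+1)\alpha(T)$ be the derivative of the volume at $L$ in the direction $T$. The functional $\alpha$ is linear and monotone. When $L+T$ is big, concavity gives
$$\operatorname{vol}(L+T)\le V\,(1+\alpha(T)/V)^{n+1}. \tag{4}$$

Let $N\le L$ be nef, and let $T$ be a difference of two nef divisors bounded by a fixed multiple of $H$. By (F1),
$$\operatorname{vol}(L\pm\theta T)\ge N^{n+1}\pm(n+1)\theta N^nT-O(\theta^2).$$
Comparison with (4) shows that, uniformly in such $T$,
$$N^n\cdot T\to\alpha(T)\quad\text{as }N^{n+1}\to V. \tag{5}$$

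### Two sequences of approximations

Let $S_m$ be the set of small sections of $mL$, and put $M_l=M_{S_{l!}}/l!$. Then $M_l\le M_{l+1}\le L$, and all these divisors agree with $H$ over $\mathcal X^\circ$. By Hironaka's theorem, $M_l$ lives on a model $\mathcal X_l$ with smooth generic fibre, obtained as the normalized blow-up of an ideal $I_l$ cosupported on $|D|$.

Prime divisors of $\mathcal X_l$ over $|D|$ are called *boundary* divisors and denoted by $Z$. The others are called *interior* and denoted by $Y$; they do not depend on $l$. Both kinds may be vertical.

The numbers $M_l^n\cdot Y$ increase to a limit $v(Y)$. Since $\lambda H-L$ is nef for large $\lambda$, we have $v(Y)\le C\,H^n\cdot Y$ uniformly in $Y$. Lemma 2, applied on $\mathcal X$ and on $Y$, gives
$$M_l^{n+1}\to V,\qquad \log\#(S_m|_Y)\le v(Y)\,m^n/n!+o(m^n). \tag{6}$$

For large $k$, the sheaf $I_l(kH)$ is generated by a finite set $S$ of small sections. For $l\ge3$, the divisor
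$$(1-2/l)M_l+(M_S/k+H)/l$$
is ample on $\mathcal X_l$ and at most $L$. Define $A_l$ by replacing its Green function with the largest psh one that is at most $g_L$.

By (L1) and compactness, this is the envelope of a smooth Green function that equals $g_L$ near $\overline{\Omega_2}$, and the contact set lies in $\Omega_2$. So (F4) applies. Thus $A_l\le L$ is ample, $A_l^{n+1}\to V$, and
$$A_l^n\cdot Y\ge(1-2/l)^nM_l^n\cdot Y. \tag{7}$$
The measures $\mu_l=c_1(A_l)^n$ are supported in $\overline{\Omega_2}$ and have uniformly bounded densities. By (5), these densities converge weak-\* in $L^\infty$. The limit measure $\mu$ satisfies $\alpha((0,u))=\int u\,d\mu$ for every continuous symmetric $u$ on any model.

## 5. The boundary carries little mass

**Lemma 4.** *For every $T\ge0$ on a birational model over $\mathcal X$,*
$$\alpha(T)\le\int g_T\,d\mu+\sum_Y\operatorname{ord}_Y(T)\,v(Y).$$

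*Proof.* Let $Y_1,\dots,Y_s$ be the interior components of $T$, with multiplicities $t_i$. Fix a small rational $\theta>0$. Apply Lemma 1 to the small sections of $m(L+\theta T)$, lowering the permitted pole orders along the $Y_i$ one at a time. There are at most $\theta mt_i$ steps along $Y_i$, and the last subgroup lies in $H^0(\mathcal X^\circ,mH)$.

We first record an estimate. Suppose that $m\le m'\le2m$, that $\psi\in H^0(\mathcal X^\circ,m'H)$, and that $\log\|\psi\|_{m'L}\le\theta m(g_T+C)$. The function $g_T$ is integrable, so the submean inequality on balls of radius $r$ gives $\log\|\psi\|\le m(C'r+\theta C_r)$ on $\Omega_2$. By (L2), $\psi$ is a global section of $m'L$ of norm at most $e^{\kappa m}$, where $\kappa\to0$ as $\theta\to0$.

In particular, elements of norm at most $2$ in the last subgroup are sections of $mL$ with
$$\log\|\phi\|\le m\min(\theta g_T,1)+\log2.$$
We bound their number using (4).

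Now consider a slice along $Y_i$ with permitted pole order $e$. Fix sections $a,b$ of a multiple of $H$, where $a$ vanishes to order exactly one on $Y_i$, and $b$ vanishes on the other $Y_j$ but not on $Y_i$. Fix a section $x$ of $H$ of norm at most $\exp(-1)$ that does not vanish on $Y_i$.

Multiply by $a^eb^{\lceil\theta m\max t_j\rceil}$, apply the estimate above, and then multiply by $x^{\lceil\kappa m\rceil}$. This injects the slice into $S_{m''}|_{Y_i}$, where $m''\le(1+\kappa')m$ and $\kappa'\to0$ with $\theta$. Using (6), we obtain
$$\operatorname{vol}(L+\theta T)\le V\Big(1+\frac\theta V\int g_T\,d\mu\Big)^{n+1}+(n+1)\theta(1+\kappa')^n\sum_i t_iv(Y_i).$$
Subtract $V$, divide by $\theta$, and let $\theta\to0$. ∎

**Proposition 5.** *Let $\sigma_l$ be the supremum of $\sum_Z\operatorname{ord}_Z(T)\,A_l^n\cdot Z$ over all $T\ge0$ that are $\mathbb Q$-linearly equivalent to $H$. Then $\sigma_l\to0$.*

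*Proof.* Suppose that along a subsequence there are such divisors $T_i$ whose boundary sums for $A_i$ are at least $c>0$. Pass to a further subsequence so that:

- the multiplicities of $T_i$ converge along every prime divisor of every $\mathcal X_l$;
- the $c_1(H)$-psh functions $-g_{T_i}$ converge in $L^1$.

This is possible because (1), with $N$ ample, bounds each multiplicity and $\int g_{T_i}c_1(H)^n$. Put $e_Y=\lim\operatorname{ord}_YT_i$, so that $\sum e_YH^n\cdot Y\le H^{n+1}$.

Fix $\gamma>0$. By (5) and dominated convergence, some $M=M_l$ satisfies
$$\sum_Ye_Y\,(v(Y)-M^n\cdot Y)\le\gamma,\qquad |M^n\cdot T-\alpha(T)|\le\gamma.$$
The second bound holds for $T=H$ and for every $T=H-N$ with $N\le H$ nef. Write $\operatorname{In}(T)=\sum_Y\operatorname{ord}_Y(T)M^n\cdot Y$.

Given $i$, take $j\gg i$ and put $T=\min(T_i,T_j)$. Then $T\ge0$ and $H-T$ is nef. Since $T_i$ has finitely many components, for large $j$ we have
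$$\sum_Y\operatorname{ord}_Y(T)\,(v(Y)-M^n\cdot Y)\le2\gamma.$$
Lemma 4 therefore gives
$$M^n\cdot T\le\int g_{T_i}\,d\mu+\operatorname{In}(T)+3\gamma.$$

On the other hand, (1) gives
$$M^n\cdot(T_i-T)=\operatorname{In}(T_i)-\operatorname{In}(T)+o(1)\qquad(i\to\infty).$$
Indeed, divisors exceptional over $\mathcal X_l$ contribute nothing, and the finitely many boundary multiplicities of $T_i-T$ on $\mathcal X_l$ tend to zero. The archimedean term tends to zero as well. The quasi-psh functions $-g_{T_i}$ and $-g_T$ have the same $L^1$ limit, and integration against a Monge–Ampère measure with continuous potentials is continuous on such families.

Adding, and using $M^nT_i=M^nH$, we get
$$\alpha(H)\le\operatorname{In}(T_i)+\int g_{T_i}\,d\mu+4\gamma+o(1).$$
Now expand $A_i^n\cdot T_i=\alpha(H)+o(1)$ by (1). By (7), its interior part is at least $\operatorname{In}(T_i)-o(1)$. Its archimedean part is $\int g_{T_i}d\mu+o(1)$, by $L^1$ and weak-\* convergence. Hence $c\le4\gamma$, which is false for small $\gamma$. ∎

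## 6. Optimizing the base conditions

By (F1) and (5), there is a rational $\delta>0$ such that $A_l-2\delta H$ is big for all large $l$. Put $\lambda=(2/\delta)^n$. Fix such an $l$ with
$$\lambda\sigma_l<\frac{H^{n+1}}{2(n+1)!}.$$
From now on write $A=A_l$ and $\mathcal X=\mathcal X_l$, with $H$ pulled back. Let $Z_1,\dots,Z_s$ be the boundary divisors, and put $\eta_j=A^n\cdot Z_j>0$.

**Proposition 6.** *There is a nef $B\le\delta H$ on a model $\mathcal X'\to\mathcal X$ such that, on the strict transforms,*
$$B\cdot A^{n-1}\cdot Z_j>A^n\cdot Z_j\quad\text{for all }j.$$

*Proof.* Take $k$ large. For $b\in\mathbb N^s$, let $h(b)$ be the logarithm of the number of small sections of $kH$ vanishing to order at least $b_j$ on each $Z_j$. Among the finitely many $b$ with $h(b)>0$, choose one maximizing
$$h(b)+\lambda k^n\sum_j\eta_jb_j.$$
The second term is at most $\lambda\sigma_lk^{n+1}$. Comparison with $b=0$ gives $h(b)\ge ck^{n+1}$ for a fixed $c>0$.

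Put $r=\lfloor\sqrt k\rfloor$, and let $\epsilon_j$ be the $j$-th basis vector. Then
$$h(b)-h(b+r\epsilon_j)\ge\lambda\eta_jk^nr.$$
This follows from maximality if $h(b+r\epsilon_j)>0$, and from $h(b)\ge ck^{n+1}$ otherwise.

By Lemma 1, some $i_j\in[0,r)$ has the following property. The set $\Sigma_j$ of sections of norm at most $2$ with orders at least $b+i_j\epsilon_j$ has at least $\exp((\lambda\eta_j-o(1))k^n)$ distinct coefficients of order $b_j+i_j$ along $Z_j$.

We now align these slices. By weak approximation, choose rational functions $\rho_j$ with a simple pole on $Z_j$ and order zero on the other $Z_i$. Since $H$ is big, a fixed multiple $c'H$ has a nonzero section $u$ such that $u$ and all $u\rho_j$ are sections of norm at most $1/2$. Put
$$S=\bigcup_j u^r\rho_j^{i_j}\Sigma_j,\qquad k'=k+c'r\le2k,\qquad B=\delta M_S/k'.$$
The elements of $S$ are small sections of $k'H$, so $B\le\delta H$.

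Every element of $S$ vanishes on $Z_j$ to order at least $b_j+r\operatorname{ord}_{Z_j}u$. Let $\Theta_j$ be the set of their coefficients of that order. Then $M_S|_{Z_j}$ is linearly equivalent to $M_{\Theta_j}$, and $\log\#\Theta_j\ge(\lambda\eta_j-o(1))k^n$.

Suppose $BA^{n-1}Z_j\le\eta_j$. Then Lemma 2 applies with $m=O(k)$ and gives
$$B^nZ_j\ge(\delta/2)^n\,n!\,\lambda\eta_j-o(1)>\eta_j.$$
By (F2), or its classical version if $Z_j$ is vertical, this implies $BA^{n-1}Z_j>\eta_j$, a contradiction. ∎

## 7. Construction of a curve

The divisors $A$ and $B$ are now fixed. Let $m$ be large and divisible, and put $q=m^{1-1/(4n)}$.

### 7.1. The archimedean place

Work on one component of $\mathcal X(\mathbb C)$ from each conjugate pair, and use conjugate data on the other. Since the metric of $A$ is Lipschitz, Cauchy's estimates on balls of radius $1/m$ show that sections of $mA$ of norm $m^{O(1)}$ have first and second derivatives of size $m^{O(1)}$.

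Let $(s_i)$ be the basis in (F4). The associated Fubini–Study form is $\omega_m=mc_1(A)+dd^cu_m$ with $|u_m|=O(\log m)$. Since $c_1(A)^n$ is supported in $\overline{\Omega_2}$, integration by parts against a cutoff gives
$$\int_{\Omega_3^c}\omega_m^n=O(m^{n-1}\log m).$$

Take independent standard Gaussian combinations $F_0,\dots,F_n$ of the $s_i$, and put $\Phi=[F_0:\dots:F_n]$. The expectation of $\Phi^*\omega_{FS}^n$ is $\omega_m^n$, and that of $\|F(x)\|^{-2n-1}$ is uniformly bounded. By Markov's inequality, we can choose $F$ with
$$\|F\|\le m^{O(1)},\qquad\int\|F\|^{-2n-1}=O(1),\qquad\int_{\Omega_3^c}\Phi^*\omega_{FS}^n=O(m^{n-1}\log m).$$
The first two bounds and the derivative estimate imply $\|F\|\ge m^{-O(1)}$ everywhere. Thus $\Phi$ is a finite morphism of degree $\asymp m^n$, with derivatives of size $m^{O(1)}$.

By the area formula, some $o\in\mathbb P^n$ has the following properties:

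- At most $m^{n-1/2}$ points of $\Phi^{-1}(o)$ lie outside $\Omega_3$. We call these points *stray*.
- At every point of $\Phi^{-1}(o)$, the Jacobian and the distance to the boundary are at least $m^{-O(1)}$.

Use unitary coordinates with $o=[1:0:\dots:0]$, and put $z_i=F_i/F_0$. By the inverse function theorem, for some $r=m^{-O(1)}$, the preimage of the ball of radius $10r$ is a disjoint union of charts $U_y$, indexed by $y\in\Phi^{-1}(o)$. Each has coordinates $z$, has diameter at most $1/m$, and avoids the boundary. The non-stray charts lie in $\Omega$.

Counting dimensions gives a complex section $h_0$ of $dH$ with $d\asymp m^{1-1/(2n)}$ that has supremum norm $1$ and vanishes at all stray points. By uniform exponential integrability, the set $\{\|h_0\|<m^{-Cd}\}$ has volume $O(m^{-aC})$ for a fixed $a>0$. For large $C$, its image misses a point $o'\ne o$ of the ball of radius $r$. Hence
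$$\|h_0\|\ge e^{-o(q)}\quad\text{on }\Phi^{-1}(o').$$
Rotate the coordinates so that $o'$ lies on the $z_n$-axis.

The real span of a lattice of sections is the sum of the complex section spaces on our chosen components. So (F3) provides the following integral sections.

- Sections $f_1,\dots,f_{n-1}$ of $mA$ with $\|f_i-F_i\|\le e^{-2q}$.
- Generators $e_1,\dots,e_N$ of $H^0(\mathcal X,mA)$, where $N=m^{O(1)}$, with $e^{-4q}\le\max_j\|e_j(x)\|\le e^{-2q}$ everywhere. To get them, adjoin lattice approximations of the $e^{-3q}s_i$ to a small basis.
- A section $h$ of $dH$ with $\|e^{-q}h-h_0\|\le e^{-q}$.

Let $C_t$ be the common zero locus of
$$f_i(t)=f_i+\sum_jt_{ij}e_j\qquad(1\le i<n).$$
Suppose all $|t_{ij}|=1$. Over $|z_n|<5r$, the curve $C_t\cap U_y$ is a graph within $e^{-5q/4}$ of the $z_n$-axis. Let $\mathbb D_y$ be its part over $|z_n|\le2r$. Then:

**(a)** On $C_t$, the section $F_n$ has one simple zero in each $\mathbb D_y$, and $\|F_n\|\ge m^{-O(1)}$ outside the parts $|z_n|<r$ of these discs.

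**(b)** The section $h$ is not identically zero on any $\mathbb D_y$, and it has a zero $y'$ in every stray $\mathbb D_y$.

Statement (a) follows from the lower bound for $\|F\|$. For (b), use a local frame of norm close to $1$. The function $e^{-q}h$ is bounded by $4$, and is at least $e^{-o(q)}$ at a point with $|z_n|<r$. At the centre of a stray disc it is $O(e^{-q})$. If it had no zero there, the positive harmonic function $\log(5/|e^{-q}h|)$ would violate Harnack's inequality.

### 7.2. Choosing the parameter

We take $t$ to be a torsion point. The height computation below follows the ideas of Gualdi–Sombra and of [DHS].

**Lemma 7.** *For large $m$, there is a Zariski dense set of torsion parameters $t$ with the following property. Every integral curve $\Gamma$ in $C_t\subset\mathcal X_{\mathbb Z[t]}$ that lies in the boundary meets the locus where $\mathcal X'\to\mathcal X$ is an isomorphism, and its strict transform satisfies $A\cdot\Gamma\le B\cdot\Gamma$.*

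*Proof.* Put $e=N(n-1)$, so that the parameter space is $\mathbb A^e_{\mathbb Z}$. Fix a boundary divisor $Z$.

*Vertical $Z$, over $p$.* The $e_j$ give a closed embedding. By Bertini, for $t$ outside a proper closed subset of $\mathbb A^e_{\mathbb F_p}$, the locus $C_t$ cuts an integral curve on each geometric component of $Z$. The strict transform of this curve is the corresponding complete intersection upstairs. The geometric components are conjugate, so Proposition 6 gives the inequality on each. The excluded set has codimension at least two in $\mathbb A^e_{\mathbb Z}$.

*Horizontal $Z$.* The incidence scheme in $Z\times\mathbb A^e$ is an affine bundle over $Z$. It is therefore integral of dimension $e+1$, and its projection to $\mathbb A^e_{\mathbb Z}$ is finite outside a closed set of codimension at least two. If $t$ avoids that set, only horizontal curves $\Gamma$ occur.

To compare heights, form the incidence scheme $I\subset Z'\times(\mathbb P^N)^{n-1}$, where $Z'$ is the strict transform. Let $J_i$ be the pullback of the canonically metrized $\mathcal O(1)$ from the $i$-th factor, and put $J=\sum J_i$. Products containing $J_i^{N+1}$ vanish. Thus $J^{e+1}=0$ on $I$, and $J^e$ acts as a positive multiple of $\prod J_i^N$.

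Let $\rho_i(x)$ be the average of $\log\|f_i(t)(x)\|$ over the unit torus. The Mahler measure of a linear form is at least its largest coefficient, so
$$-4q\le\rho_i\le O(\log m).$$
Each $mA+(0,\rho_i)$ has a continuous psh Green function. Apply the multilinear form of (1) to the $n-1$ equations of $I$, integrating over one torus at a time. This gives
$$(B-A)\prod_iJ_i^N\cdot I=(B-A)\prod_i\big(mA+(0,\rho_i)\big)\cdot Z'=m^{n-1}\big((B-A)A^{n-1}Z'+o(1)\big).$$
The right side is positive by Proposition 6. By (F1), applied to $J+\varepsilon B$ and $\varepsilon A$, the divisor $J+\varepsilon(B-A)$ is big for small $\varepsilon>0$.

Its height is therefore nonnegative off a proper closed subset of $I$. Enlarge that subset to contain the locus where $\mathcal X'\to\mathcal X$ is not an isomorphism. Its image in the parameter space is not dense. Torsion parameters have $J$-height zero, so the required inequality holds for all torsion $t$ off a hypersurface.

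*Existence of $t$.* It remains to prove the following. Given a closed $Q\subset\mathbb A^e_{\mathbb Z}$ of codimension at least two and a polynomial $G\ne0$, there is a torsion point $t$ with $G(t)\ne0$ whose closure avoids $Q$.

We induct on $e$; for $e=0$ the set $Q$ is empty. The points of $\mathbb A^{e-1}_{\mathbb Z}$ whose whole fibre lies in $Q$ form a closed set $Q'$ of codimension at least two, and the image of $Q$ is not dense. Choose a torsion $t'$ outside that image, with closure avoiding $Q'$ and with $G(t',\cdot)\ne0$. Then $Q$ meets $\mathbb A^1_{\mathbb Z[t']}$ in finitely many closed points. A root of unity of large prime order avoids these points and the zeros of $G(t',\cdot)$. ∎

## 8. Proof of Theorem A

Fix a proper closed subset $P\subset\mathcal X$. Choose $t$ as in Lemma 7, so general that the generic fibre of $C_t$ is a smooth curve with no component in any of the following:

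- $P$, the boundary, or the locus where $\mathcal X'\to\mathcal X$ is not an isomorphism;
- the supports of fixed effective representatives of $A-2\delta H$ and $\delta H-B$.

Let $\mathcal S$ be a regular projective model of one component, with a morphism to $\mathcal X'$, and let $\Delta$ be the preimage of the boundary. Every component $\Gamma$ of $\Delta$ satisfies
$$A\cdot\Gamma\le B\cdot\Gamma. \tag{8}$$
Indeed, either $\Gamma$ is contracted in $\mathcal X$, so that $A\cdot\Gamma=0$, or Lemma 7 and the projection formula apply.

Ample complete intersection curves are connected. Hence each component of $\mathcal S(\mathbb C)$ is one of the curves of §7.1, for a conjugate of $t$. Let $E$ be the union of all non-stray discs $\mathbb D_y$. It is symmetric, meets every component, and maps into $\Omega$.

We claim that the matrix in (F5) is negative definite. Suppose not. Its off-diagonal entries are nonnegative, so by Perron–Frobenius it has a nonzero eigenvector $(w_\Gamma)\ge0$ with nonnegative eigenvalue. Put $W=\sum w_\Gamma\hat\Gamma\ge0$.

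The measure $c_1(W)$ is positive and supported on $E$, where each $g_\Gamma$ vanishes. So $W\cdot\Gamma=W\cdot\hat\Gamma\ge0$, and $W$ is nef. Put $\beta=W\cdot H$. Then $\beta\ge W\cdot\mathbf 1=\deg W$. Also $\beta>0$: if $\deg W=0$, then $W$ is a nonzero sum of whole fibres. Since $W$ is nef, (1) gives
$$2\delta\beta\le W\cdot A=\sum_\Gamma w_\Gamma\,A\cdot\Gamma+\int g_W\,c_1(A). \tag{9}$$
By (8), the sum is at most $W\cdot B\le\delta\beta$.

To bound the integral, put $u=\max(\log\|F_n\|,-C\log m)$ with $C$ large. Then $|u|=O(\log m)$. By (a), the measure $\nu=mc_1(A)+dd^cu$ is positive, is supported in the discs $\mathbb D_y$, and has mass one on each. Green's formula gives
$$m\int g_W\,c_1(A)\le\int g_W\,d\nu+O(\log m)\deg W.$$

On non-stray discs, $g_W=0$. Around a stray disc, $g_W$ is nonnegative and harmonic on $|z_n|<4r$. By Harnack's inequality and (b),
$$\int g_W\,d\nu\le9\sum_{y\text{ stray}}g_W(y')\le9\,W\cdot\big(dH+(q+1)\mathbf 1\big)\le9(d+q+1)\beta.$$
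The middle inequality is (1) for the effective divisor of the small section $h$ of $dH+(q+1)\mathbf 1$; it uses that $W$ is both nef and effective.

Since $d+q=o(m)$, inequality (9) becomes $2\delta\beta\le(\delta+o(1))\beta$, with an error independent of $t$ and $W$. This is impossible for large $m$, and the claim follows.

By (F5), the curve has infinitely many integral points with all conjugates in $\Omega$. Only finitely many of them lie in $P$. As $P$ was arbitrary, Theorem A follows. ∎

## 9. The consequences

**Proof of Theorem B.** Assume 2, and let $f\ne0$. For large $i$, the value $f(x_i)$ is a nonzero algebraic integer, so $\int\log|f|\,d\delta_{x_i}\ge0$. Upper semicontinuity of $\log|f|$ gives 1.

Assume 1. Let $\varphi_1,\dots,\varphi_s$ be continuous symmetric functions with $\int\varphi_j\,d\mu=0$. In $(\mathcal U\times\mathbb A^s)(\mathbb C)$, consider
$$\tilde K=\{(x,y):x\in\operatorname{supp}\mu,\ |y_j|=e^{-\varphi_j(x)}\}.$$
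Let $\sum_b f_by^b\in R[y]$ have a coefficient $f_b\ne0$. By Cauchy's inequality, its supremum on $\tilde K$ is at least
$$\sup_{\operatorname{supp}\mu}|f_b|e^{-b\cdot\varphi}\ge\exp\int(\log|f_b|-b\cdot\varphi)\,d\mu\ge1.$$

Fix $\varepsilon>0$ and a neighbourhood $\Omega$ of $\operatorname{supp}\mu$. Theorem A gives a dense set of integral points $(x,y)$ whose conjugates all satisfy $x\in\Omega$ and $|y_j|<e^{\varepsilon-\varphi_j(x)}$. Choose one with all $y_j\ne0$ and with $x$ outside a prescribed proper closed subset. The norm of $y_j$ is a nonzero integer, so $\int\varphi_j\,d\delta_x<\varepsilon$.

Include both signs of each test function. Then diagonalize over countably many test functions, neighbourhoods and closed subsets. ∎

**Proof of Corollary C.** Let $\ell$ be the supremum in the statement. If $\inf(g-a\log|f|)$ is finite, then $a\deg f\le1$. The product formula then bounds $h_g(x)$ below by this infimum whenever $f(x)\ne0$. So the essential minimum is at least $\ell$.

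Let $t>\ell$, and let $K$ be the polydisc of large radius $\rho$. We claim that no pair $(a,f)$ satisfies $a\log|f|\le g-t$ on $K$.

Suppose one does. Since $\sup_K|f|\ge\rho^{\deg f}$, we have $a\deg f\le1+o(1)$ as $\rho\to\infty$. The Bernstein–Walsh inequality gives $a\log|f(z)|\le(1+o(1))\log|z|$ outside $K$. For fixed small $\varepsilon$ and large $\rho$, it follows that
$$\inf_{\mathbb C^n}\big(g-(1-\varepsilon)a\log|f|\big)\ge(1-\varepsilon)t+\varepsilon\min g>\ell,$$
a contradiction.

By the claim and Cauchy's inequality, no nonzero integer polynomial has absolute value less than $1$ on $\{(z,y):z\in K,\ |y|=e^{t-g(z)}\}$. As in the proof of Theorem B, Theorem A now gives, for every $\varepsilon>0$, a dense set of integral points with $h_g(x)=\int g\,d\delta_x<t+\varepsilon$. Let $t\downarrow\ell$ and diagonalize. ∎
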